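\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage{thmtools,thm-restate}
\declaretheorem[numberwithin=subsection]{theorem}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[sibling=theorem]{proposition}
\declaretheorem[sibling=theorem]{lemma}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}

\title{The $p$-curvature of the Hitchin connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

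\begin{document}

\begin{abstract}
We determine the $p$-curvature of the Hitchin connection for $\SL_r$ at level $k\geq 2$, for almost all $p$. On every non-isotrivial family of curves it vanishes exactly when $p\equiv\pm1$ modulo $k+r$. We deduce the Grothendieck-Katz conjecture for these connections. For $\SL_2$ over the moduli of curves we prove its strong form, for all subquotients of all tensor constructions, at every level and in every genus $g\geq2$. We also show that abelianization by spectral curves fails in general, even in a cohomological form. The main tool is that the inverse Cartier transform permutes the Galois conjugates of the Wess-Zumino-Witten modular functor.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the arithmetic of the Hitchin connection. Our aim is to compute its $p$-curvature, and to show that this accounts for all cases in which its monodromy is finite.

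In \cite{Hit}, Hitchin constructed a flat projective connection on the Verlinde bundle $\VV=\VV(\SL_r,k)$ of non-abelian theta functions over a family of curves of genus $g\geq2$. It agrees with the connection of the Wess-Zumino-Witten (WZW) model \cite{Las}, and its monodromy gives the quantum representations of mapping class groups \cite{AU15}. In contrast with the Mumford-Welters connection on abelian theta functions, this monodromy is usually infinite, by work of Funar \cite{Fun} and Masbaum \cite{Mas} (see also \cite{LPS}). There are sporadic exceptions. Baier, Bolognesi, Martens and Pauly \cite{BBMP25} recently explained the one for $\SL_2$ at level four by means of theta functions on Prym varieties.

The same authors had constructed the Hitchin connection in positive characteristic \cite{BBMP23}. In \cite{BBMP25} they ask for a computation of its $p$-curvature, and whether the outcome agrees with the Grothendieck-Katz conjecture. This conjecture predicts that a connection whose $p$-curvature vanishes for almost all $p$ has finite monodromy.

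Katz \cite{Ka72} proved the conjecture for Gauss-Manin connections, by relating the $p$-curvature to the Kodaira-Spencer map. For their subquotients it is open in general (see \cite{And} for a conditional result). The difficulty is that vanishing $p$-curvature makes the monodromy unitary, whereas one needs all its Galois conjugates to be unitary. The same difficulty arises for rigid connections \cite{EG20}. Esnault and Groechenig \cite{EG26} recently overcame it for \emph{privileged} local systems, which are singled out by their local monodromy and the dimension of their space of first-order deformations. For the Knizhnik-Zamolodchikov equations, which are the genus zero counterpart of our problem, the $p$-curvature is studied in \cite{EV,VV,TV}.

We show here that the $p$-curvature of the Hitchin connection is the Frobenius pull-back of the Higgs field of a Galois conjugate of the quantum representation. This leads to a simple reciprocity law, and to a proof of the conjecture. The same Higgs fields give an obstruction to Atiyah's proposal \cite[\S6.3]{Ati} to abelianize the Hitchin connection using spectral curves, whose status is described as unclear in \cite{BBMP25}.

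\subsection{Statement of the main results}

Throughout, $r\geq2$ and $\kappa=k+r$. A \emph{family} is a family $\calC\to S$ of smooth projective curves of genus $g\geq2$ over a smooth connected complex quasi-projective variety. The Hitchin connection on $\VV_S$ induces an ordinary flat connection on $\End(\VV_S)$. By its monodromy and its $p$-curvature we mean those of $\End(\VV_S)$.

These data have a model over a subring $A\subset\CC$ that is smooth over $\ZZ$. For a closed point $s\in\Spec A$, we write $\FF_s$ for an algebraic closure of the residue field and $p$ for its characteristic. A subscript $s$ denotes reduction to $\FF_s$. \emph{Almost all} $s$ means all closed points of some dense open subset. For a family defined over a number field, this amounts to all but finitely many primes.

\begin{restatable*}{theorem}{mainA}\label{thmA}
Let $k\geq2$ and let $\calC\to S$ be a non-isotrivial family. For almost all $s$ the following are equivalent:
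\begin{itemize}
\item[(i)] the $p$-curvature of the Hitchin connection vanishes at $s$;
\item[(ii)] the connection on $\End(\VV_S)_s$ becomes trivial on a finite \'etale cover;
\item[(iii)] $p\equiv\pm1 \pmod{k+r}$.
\end{itemize}
\end{restatable*}

Since $\kappa\geq4$ here, the last condition holds for almost all $p$ only if $\kappa$ is $4$ or $6$. We prove that these are indeed the sporadic cases.

\begin{restatable*}{corollary}{mainB}\label{corB}
For a non-isotrivial family the following are equivalent:
\begin{itemize}
\item[(i)] the $p$-curvature of the Hitchin connection vanishes for almost all $s$;
\item[(ii)] the Hitchin connection has finite monodromy;
\item[(iii)] $k=1$, or $(r,k)$ is one of $(2,2)$, $(2,4)$, $(3,3)$, $(4,2)$.
\end{itemize}
\end{restatable*}

In particular, outside this list the monodromy is infinite on every non-isotrivial family. The list includes $\SL_2$ at level two, which is left open in \cite{BBMP25} (for the corresponding quantum representation see \cite{Wri}).

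The Hitchin connection can be reducible, and the conjecture applies separately to each constituent of each tensor construction on it. Our main result covers all of these for $\SL_2$. Call a stable curve \emph{maximally degenerate} if it has $3g-3$ nodes.

\begin{restatable*}{theorem}{mainC}\label{thmC}
Suppose that $r=2$ or $k=2$. Let $\calC\to S$ be a family such that the closure of the image of $S$ in $\overline{M}_g$ contains a maximally degenerate curve. Let $W$ be a flat subquotient of a finite direct sum of tensor powers of $\End(\VV_S)$. If the $p$-curvature of $W$ vanishes for almost all $s$, then $W$ has finite monodromy.
\end{restatable*}

The hypothesis on $S$ holds, for instance, if $S$ dominates $M_g$ or the hyperelliptic locus. By the proof of \cite[Theorem 10.2]{Ka82}, the theorem gives Katz's conjecture for these connections: the Lie algebra of the differential Galois group is the smallest algebraic Lie algebra containing almost all $p$-curvatures. We need no rigidity of $W$, and no knowledge of how $\VV$ decomposes.

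Our last result concerns abelianization.

\begin{restatable*}{theorem}{mainD}\label{thmD}
Let $r=2$, let $k+2\geq5$ be prime, and let $\calC\to S$ be a family dominating $M_g$. Let $f:Y\to S$ be a smooth morphism of varieties of relative dimension $d$, and $\mathcal{L}$ a local system on $Y$ with finite monodromy. Suppose that, over a dense open subset of $S$, an irreducible constituent of $\VV_S$ is projectively isomorphic to a subquotient of some $R^if_*\mathcal{L}$. Then
$$d\geq \tfrac12(g-1)(k-1).$$
\end{restatable*}

The space of smooth spectral curves has $d=3g-3$, and the Mumford-Welters connection on it has finite monodromy. So for primes $k+2\geq11$ the Hitchin connection does not occur in its cohomology with coefficients in abelian theta functions, in any degree. Twisting by rational powers of the discriminant does not change this.

Two limitations should be noted. The set of excluded primes is not effective, and we do not prove Theorem \ref{thmC} when both $r$ and $k$ are at least $3$.

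The proofs owe much to two sources. Godfard \cite{Go24,Go25} applied non-abelian Hodge theory to all bundles of a modular functor at once, and so constructed the Hodge structures that we use. We follow his method, with the inverse Cartier transform \cite{OV} in place of the Simpson correspondence. The idea of using the resulting Higgs-de Rham flow \cite{LSZ19} on rigid objects, and of comparing it with Galois conjugation, is due to Esnault and Groechenig \cite{EG20,EG26}. To reach subquotients we add an argument on the fiber at a maximally degenerate curve.

\subsection{Organization}
Section \ref{sec:mf} collects what we need about modular functors, their Galois conjugates and their Hodge structures. Section \ref{sec:hodge} determines which conjugates have vanishing Higgs field on a given family. Section \ref{sec:cartier} identifies the Hitchin connection modulo $p$ as an inverse Cartier transform. The results above are deduced in Section \ref{sec:final}.

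\section{Modular functors and their conjugates}\label{sec:mf}

For $k=1$ the monodromy is finite, because level-rank duality identifies the Hitchin connection with the dual of a Mumford-Welters connection \cite{Bel}. From now on we assume $k\geq2$.

\subsection{Modular functors}\label{sub:mf}
We use the formulation of \cite[\S2]{Go25}, which is equivalent to that of \cite{BK}. Fix a sufficiently divisible integer $N$, and let $\MM_{g,n}$ be the stack denoted there by $\overline{\mathcal{M}}{}_g^n(N,N)$. It is obtained from $\overline{\mathcal{M}}_{g,n}$ by extracting $N$-th roots of the branches of the boundary, of the tangent lines at the marked points, and of a power of the Hodge line bundle. It is a smooth proper connected Deligne-Mumford quotient stack with coarse space $\overline{M}_{g,n}$. These stacks, and the gluing, forgetful and permutation maps between them, are defined over $\overline{\QQ}$. We put $\MM_g=\MM_{g,0}$.

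A \emph{modular functor} has a finite set of colors, with an involution $\lambda\mapsto\lambda^\dagger$ and a vacuum $0$. It consists of flat bundles $V_g(\lambda_1,\dots,\lambda_n)$ on the $\MM_{g,n}$, together with horizontal isomorphisms for the gluing, forgetful and permutation maps. The gluing isomorphism writes the restriction to a boundary divisor as a sum over the colors $\mu$ of the node. The term for $\mu$ is the bundle of the normalized curve, with new colors $\mu,\mu^\dagger$, tensored with the dual of the line $V_0(\mu,\mu^\dagger)$. The axioms are commutative diagrams, each involving finitely many bundles.

A modular functor has a central charge, which is a root of unity, and it defines a ribbon fusion category whose simple objects are the colors. For fixed central charge, every ribbon equivalence between these categories is induced by an isomorphism of modular functors. This is \cite[\S5]{Go24}, based on \cite{BK,AU12,EP}. All our isomorphisms will be the identity on colors.

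For each maximally degenerate curve $P$ we fix a $\overline{\QQ}$-point $x_P$ of $\MM_g$ above it, obtained by gluing three-pointed spheres. The gluing isomorphisms give
\begin{equation}\label{pants}
V_g|_{x_P}=\bigoplus_c V_c,
\end{equation}
where $c$ runs over the colorings of the nodes. Up to the lines just mentioned, $V_c$ is a tensor product of $2g-2$ spaces $V_0(\lambda,\mu,\nu)$.

Let $\calV$ be the WZW modular functor of $\SL_r$ at level $k$ \cite{TUY}, \cite[Chapter 7]{BK}. From now on $V_g(\cdots)$ denotes its bundles. The colors are the vectors $\lambda\in\ZZ^r$ with
$$\lambda_1\geq\dots\geq\lambda_r\geq\lambda_1-k,$$
taken modulo $(1,\dots,1)$. Write $\eps_i$ for the standard basis, $|\lambda|=\sum\lambda_i$ and $\omega=\eps_1$. The product $\lambda\otimes\omega$ is the sum of those $\lambda+\eps_i$ that are colors. With $t^x=e^{2\pi ix/\kappa}$, the twists $\vartheta_\lambda=t^{(\lambda,\lambda+2\rho)/2}$ satisfy
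\begin{equation}\label{twists}
\vartheta_\omega^2=t^{\,r-1/r},\qquad
\vartheta_{\lambda+\eps_i}=\vartheta_\lambda\,\vartheta_\omega\, t^{\,\lambda_i+1-i-|\lambda|/r}.
\end{equation}

Over the locus of smooth curves, $\End(V_g)$ descends to $\mathcal{M}_g$. By Laszlo's theorem \cite{Las} it is isomorphic there to $\End(\VV)$ with the Hitchin connection (in genus two one may take this as the definition). The isomorphism is algebraic, since the WZW connection has regular singularities \cite{TUY}.

\subsection{Galois conjugates}
Consider a modular functor with the same colors and ranks as $\calV$. We call its \emph{constants} the central charge, the twist of $\omega$, and the eigenvalues $\alpha,\beta$ of the braiding on the two summands $2\eps_1$ and $\eps_1+\eps_2$ of $\omega\otimes\omega$. All four are read off from the bundles and permutation isomorphisms over the zero-dimensional stack $\MM_{0,3}$.

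\begin{lemma}\label{recognition}
Two modular functors with the colors and ranks of $\calV$ are isomorphic if they have the same constants.
\end{lemma}

\begin{proof}
It suffices to compare the ribbon categories. We use the theorem of Kazhdan and Wenzl \cite[Theorem $\mathrm{A}_\ell$]{KW} (see also \cite{FMR}). It says that a fusion category with these fusion rules is determined, up to a monoidal equivalence preserving the colors, by two numbers. The first is the parameter $q$ of a Hecke generator $h=q(1-e)-e$ satisfying the braid relation, where $e$ is the projection of $\omega\otimes\omega$ onto $\eps_1+\eps_2$. The second is the scalar
$$\omega\longrightarrow\omega\otimes\omega^{\otimes r}\xrightarrow{\ h_r\cdots h_1\ }\omega^{\otimes r}\otimes\omega\longrightarrow\omega,$$
formed with an inclusion of the unit into $\omega^{\otimes r}$ and its retraction.

In our situation we can take $h$ to be $-\beta^{-1}$ times the braiding. Then $q=-\alpha/\beta$, and naturality of the braiding shows that the scalar is $(-\beta)^{-r}$. So the two categories are monoidally equivalent. The equivalence preserves $e$, hence the braiding on $\omega\otimes\omega$, and it preserves the twist of $\omega$. As every simple object is a summand of a power of $\omega$, it is a ribbon equivalence.
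\end{proof}

We take $N$ divisible by $2r\kappa$, and such that the constants of $\calV$ are $N$-th roots of unity. An automorphism $\tau$ of $\CC$ acts on the coefficients of local systems, and so gives a new modular functor $\tau\calV$. If $\tau$ acts on $N$-th roots of unity by $a\in(\ZZ/N)^\times$, the constants are raised to the power $a$. By Lemma \ref{recognition}, $\tau\calV$ depends up to isomorphism only on $a$. We denote it by $\calV^a$, and its algebraic flat bundles by $V^a_g(\cdots)$.

\subsection{Hodge structures}\label{sub:hs}
By a \emph{variation} we mean a polarizable complex variation of Hodge structures. We record only the first Hodge index, call it the \emph{degree}, and allow it to be rational. The associated graded of the Hodge filtration is a Higgs bundle
$$E=\bigoplus_jE^j,\qquad \theta:E^j\to E^{j-1}\otimes\Omega^1.$$
If $\theta=0$ the monodromy is unitary. We use the following standard facts.
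\begin{itemize}
\item[(H1)] On a smooth quasi-projective variety, a variation is a sum $\bigoplus L_i\otimes H_i$. Here the $L_i$ are variations with irreducible, pairwise non-isomorphic local systems, and the $H_i$ are constant Hodge structures. The structure of variation on an irreducible local system is unique up to a shift \cite[Proposition 1.13]{Del}.
\item[(H2)] On a smooth projective variety, $(E,\theta)$ is polystable with vanishing rational Chern classes \cite{Sim}.
\item[(H3)] On a smooth projective curve, $\sum_j j\deg E^j\geq0$, with equality if and only if $\theta=0$. This follows by applying (H2) to the Higgs subbundles $\bigoplus_{i\leq j}E^i$.
\end{itemize}

\begin{theorem}[Godfard \cite{Go24,Go25}]
The bundles of any modular functor can be made into variations in such a way that the gluing, forgetful and permutation isomorphisms are isomorphisms of variations.
\end{theorem}

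We fix such a structure on each $\calV^a$, and write $(E^a_g,\theta^a)$ for the Higgs bundle of $V_g^a$. One may shift the degrees on $V^a_g(\lambda_1,\dots,\lambda_n)$ by $\sum\delta(\lambda_i)$, for any rational-valued function $\delta$ with $\delta(0)=0$. We use this to put all lines $V_0^a(\mu,\mu^\dagger)$ in degree zero. Degrees are then additive under gluing.

\subsection{A criterion for finite monodromy}
The next lemma is a weak form of the integrality of quantum representations, which for $r=2$ and $\kappa$ prime goes back to \cite{MR}.

\begin{lemma}\label{integral}
The eigenvalues of the monodromy of $\End(V_g)$ are algebraic integers.
\end{lemma}

\begin{proof}
By \cite{AU15} we may work with the space $V(\Sigma)$ that the skein-theoretic TQFT of \cite{Bla} attaches to the surface $\Sigma$. For a connected $3$-manifold $M$, the colored ribbon graphs in $M$ span $V(\partial M)$, by the surgery argument of \cite[Proposition 1.9]{BHMV}. Framed oriented links colored by $\omega$ already span. Indeed, morphisms between powers of $\omega$ are generated by braids and by the two vertices joining $\omega^{\otimes r}$ to the unit. In a graph without ends the two kinds of vertices are equal in number. They can be brought together in pairs and replaced by antisymmetrizers, which are combinations of braids.

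Let $R=\ZZ[e^{2\pi i/N}]$, and let $\Lambda\subset\operatorname{End}V(\Sigma)$ be the $R$-span of the operators of such links in $\Sigma\times[0,1]$. It spans $\operatorname{End}V(\Sigma)$ over $\CC$, and it is stable under conjugation by mapping classes. Choose bases of $V(\Sigma)$ and of its dual given by links in the two handlebodies of a Heegaard splitting of $S^3$. Up to one common constant, the matrix coefficients of a link operator are then $\mathfrak{sl}_r$ polynomials of links in $S^3$, and these lie in $R$. Hence $\Lambda$ is a finitely generated abelian group. Each mapping class therefore satisfies a monic integer polynomial on $\Lambda$, and so on $\operatorname{End}V(\Sigma)$.
\end{proof}

\begin{corollary}\label{criterion}
Let $W$ be a subquotient of a sum of tensor powers of $\End(V_g)$, pulled back to a smooth connected variety. If $\tau W$ is unitary for every automorphism $\tau$ of $\CC$, then $W$ has finite monodromy.
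\end{corollary}

\begin{proof}
By Lemma \ref{integral} and Kronecker's theorem, the eigenvalues of the monodromy are roots of unity. As $W$ is unitary, its monodromy group is a finitely generated linear torsion group. It is finite by Schur's theorem.
\end{proof}

\section{Hodge degrees and Higgs fields}\label{sec:hodge}

\subsection{Four-pointed spheres}
As in \cite{Mas,LPS}, we start from local systems of rank two. Choose an integer representing $a$ and put $\langle x\rangle=\sin(\pi ax/\kappa)$. Let $x_1,x_2,y_1,y_2$ be integers that are distinct modulo $\kappa$. The pairs $\{t^{ax_1},t^{ax_2}\}$ and $\{t^{ay_1},t^{ay_2}\}$ interlace on the unit circle exactly when
\begin{equation}\label{interlace}
\prod_{i,j}\langle x_i-y_j\rangle<0.
\end{equation}

\begin{lemma}\label{ranktwo}
Each of the following local systems is irreducible of rank two. It is unitary if and only if \eqref{interlace} holds for the indicated pairs.
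\begin{itemize}
\item[(i)] $V_0^a(\lambda,\omega,\omega,\nu^\dagger)$, where $\nu=\lambda+\eps_i+\eps_j$ with $i<j$, and both $\lambda+\eps_i$ and $\lambda+\eps_j$ are colors. The pairs are $\{\ell,0\}$ and $\{\ell-1,-1\}$, with $\ell=\lambda_i-\lambda_j+j-i$.
\item[(ii)] $V_0^a(\lambda,\omega,\omega^\dagger,\lambda^\dagger)$ for $\lambda=m\eps_1$, $1\leq m\leq k-1$. The pairs are $\{m,-1\}$ and $\{m-1,-r\}$.
\item[(iii)] $V_0^a(\lambda,\omega,\omega^\dagger,\lambda^\dagger)$ for $\lambda=\eps_1+\dots+\eps_m$, $1\leq m\leq r-1$. The pairs are $\{1,-m\}$ and $\{1-m,-r\}$.
\end{itemize}
In the unitary case the variation has a single degree. Otherwise it has two degrees differing by one, and non-zero Higgs field.
\end{lemma}

\begin{proof}
The ranks follow from the fusion rules. We compute the local monodromy for $a=1$; conjugation then replaces $t$ by $t^a$. Let $D_{12},D_{23},D_{13}$ be the Dehn twists around pairs of marked points. Their eigenvalues are the twists of the intermediate colors. By the lantern relation, $D_{12}D_{23}D_{13}$ is the product of the twists of the four marked points. Put
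$$Q=(\vartheta_\lambda\vartheta_\omega)^{-1}t^{|\lambda|/r}D_{12},\qquad c_u=\lambda_u+1-u.$$
By \eqref{twists}, $Q$ has the eigenvalue $t^{c_u}$ for each intermediate color $\lambda+\eps_u$.

In case (i), $R=\vartheta_\omega^{-2}t^{1/r-1}D_{23}$ has eigenvalues $1,t^{-2}$. The lantern relation and \eqref{twists} show that $QR$ has eigenvalues $t^{c_i-1},t^{c_j-1}$. Dividing $Q$ by $t^{c_j}$ gives the stated pairs. We have $\ell\geq2$ because $\lambda+\eps_j$ is a color, and $\ell\leq\kappa-2$ because $\lambda+\eps_i$ is one.

In cases (ii) and (iii), $R=t^{-r}D_{23}$ has eigenvalues $1,t^{-r}$. The same computation shows that $QR$ has the eigenvalues $t^{\lambda_u-u}$, for the two $u$ such that $\lambda-\eps_u$ is a color. This gives the stated pairs.

In every case $R$ is a pseudo-reflection, and the four eigenvalues of $Q$ and $QR$ are distinct. Up to roots of unity, $Q$ and $R$ generate the monodromy. By \cite[Proposition 3.3, Corollary 4.7]{BH}, such a group is irreducible, and it is unitary exactly when the eigenvalues of $Q$ and $QR$ interlace. The last assertions follow from irreducibility and (H1).
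\end{proof}

\subsection{Closed surfaces}
A \emph{path} is a sequence of colors, each obtained from the previous one by adding some $\eps_i$. Its degree is the sum, over its steps $\mu\to\mu'$, of the degrees of the lines $V^a_0(\mu,\omega,\mu'^\dagger)$. Write $\omega^m$ for $m$ marked points colored $\omega$. Degenerating to a chain of spheres shows that the degrees of $V_0^a(\lambda,\omega^m,\nu^\dagger)$ are those of the paths of length $m$ from $\lambda$ to $\nu$.

\begin{proposition}\label{closed}
Let $g\geq2$. If $a\equiv\pm1\pmod\kappa$, then $V_g^a$ is concentrated in degree zero. Otherwise its Higgs field is non-zero.
\end{proposition}

\begin{proof}
Suppose that $a\equiv\pm1$. All local systems in Lemma \ref{ranktwo}(i) are then unitary. So exchanging two consecutive steps of a path, when the result is again a path, does not change the degree.

Any two paths from $0$ with the same length and endpoint are related by such exchanges. To see this, lift them to paths of partitions, which end at the same partition $\nu$. Every partition satisfying the inequalities of a color is reached by a path from $0$: remove boxes one at a time from the last row of maximal length. If our two paths pass through $\nu-\eps_i$ and $\nu-\eps_j$ with $i\neq j$, then the coordinatewise minimum $\nu-\eps_i-\eps_j$ is again such a partition. A path to it has two continuations to $\nu$, which differ by one exchange. We conclude by induction on the length.

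Hence each $V_0^a(\omega^m)$ has a single degree. The same then holds for each $V_0^a(\lambda_1,\dots,\lambda_n)$, since its tensor product with suitable non-zero $V^a_0(\lambda_i^\dagger,\omega^{m_i})$ is a summand of a boundary restriction of some $V_0^a(\omega^m)$. For $V^a_0(\lambda_1,\lambda_1^\dagger,\dots,\lambda_g,\lambda_g^\dagger)$ this degree is zero, as one sees by letting each pair of points bubble off along a node colored $0$. The sum of these bundles is the restriction of $V^a_g$ to the $g$-nodal rational curves. This proves the first statement.

Conversely, suppose that the Higgs field of $V_g^a$ vanishes. Restrict to the same rational curves, with nodes colored $\lambda,\omega,0,\dots,0$. We find that all local systems in Lemma \ref{ranktwo}(ii) and (iii) are unitary. The product \eqref{interlace} in case (ii) equals that for the pairs $\{m,-1\}$ and $\{0,-r\}$. In case (iii) it equals that for $\{1,-m\}$ and $\{0,-r\}$. As $-r\equiv k$, the chord from $1$ to $t^{ak}$ therefore separates
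$$t^a,\dots,t^{(k-1)a}\qquad\text{from}\qquad t^{-a},\dots,t^{-(r-1)a}.$$
These are all the remaining $\kappa$-th roots of unity. So $I=\{0,a,\dots,(k-1)a\}$ is a cyclic interval in $\ZZ/\kappa$. Reducing $a$ to the range $0<a<\kappa$, we get
$$1=|I\setminus(I+a)|=\min(a,\kappa-a,k,r).$$
Since $k,r\geq2$, this forces $a\equiv\pm1$.
\end{proof}

\subsection{Families}\label{sub:fam}
By \cite[Theorem 1]{KV}, each $\MM_{g,n}$ has a finite flat cover by a smooth projective variety $Z$, defined over $\overline{\QQ}$. Given a family $\calC\to S$, take a component of $S\times_{\overline{\mathcal{M}}_g}Z$ dominating $S$, then compactify and resolve it. We obtain a smooth connected projective variety $X$ with a morphism to $\MM_g$, and a dense open subset $X^\circ\subset X$ that is finite \'etale over a dense open subset of $S$. The pull-backs of $\End(\VV_S)$ and $\End(V_g)$ to $X^\circ$ agree. Finiteness of the monodromy, and for almost all $s$ vanishing of the $p$-curvature, can thus be tested on $X$.

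\begin{proposition}\label{families}
If the family is not isotrivial, the Higgs field of $V_g^a|_X$ vanishes if and only if $a\equiv\pm1\pmod\kappa$.
\end{proposition}

\begin{proof}
One direction is Proposition \ref{closed}. Suppose that $a\not\equiv\pm1$. The class $\sum_j j\,c_1((E_g^a)^j)$ descends to a $\QQ$-divisor class $D$ on $\overline{M}_g$. It is nef by (H3). By Proposition \ref{closed}, $\theta^a$ is non-zero along some curve in $Z$, so $D$ is not numerically trivial.

By \cite[Theorem 0.9]{GKM}, a non-trivial nef class on $\overline{M}_g$ is big, with exceptional locus contained in the boundary. In particular $D$ has positive degree on every complete curve that meets $M_g$. Some curve in $X$ maps onto such a curve, and by (H3) the Higgs field is non-zero on its normalization.
\end{proof}

\section{The Hitchin connection as an inverse Cartier transform}\label{sec:cartier}

\subsection{The inverse Cartier transform}
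Let $Y$ be smooth over an algebraically closed field of characteristic $p$, with a lift to the Witt vectors $W_2$. Let $F$ be the absolute Frobenius. The inverse Cartier transform $C^{-1}$ of \cite{OV} (see \cite{LSZ15} for an explicit construction) is a Frobenius-semilinear exact equivalence. It takes Higgs sheaves that are nilpotent of exponent less than $p$ to flat sheaves whose $p$-curvature is nilpotent of exponent less than $p$. It has the following properties.
\begin{itemize}
\item[(C1)] Locally $C^{-1}(E,\theta)$ is $F^*E$, and its $p$-curvature is $F^*\theta$, up to a sign convention. If $\theta=0$, it is globally $F^*E$ with its canonical connection.
\item[(C2)] On vector bundles it commutes with pull-back along morphisms of $W_2$-lifts. It commutes with duals and tensor products when $p$ is large compared with the ranks.
\end{itemize}
The construction is \'etale local, so it applies to Deligne-Mumford stacks. Any finite diagram of our stacks has a model over a ring \'etale over $\ZZ$. Its reductions therefore have canonical $W_2$-lifts, which we always use.

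\subsection{Returning to characteristic zero}\label{sub:ultra}
Let $\Sigma$ be a Zariski dense set of closed points of $\Spec A$. Choose an ultrafilter $\calU$ on $\Sigma$ that contains the trace of every dense open subset. We say \emph{most} $s$ for a set of $s$ belonging to $\calU$. The ultraproduct $K=\prod_s\FF_s/\calU$ is algebraically closed, of characteristic zero, and has the cardinality of the continuum. The map $A\to K$ is injective, so it extends to an isomorphism $\CC\cong K$, which we fix. The Frobenius maps of the $\FF_s$ define an automorphism $\sigma$ of $\CC$.

Every object of finite presentation over $\CC=K$ now has reductions to $\FF_s$ for most $s$. For objects defined over $A$ these are the usual reductions. For flat bundles $H,H'$ on one of our proper stacks, generic base change gives
\begin{equation}\label{homs}
\Hom_\nabla(H,H')=\prod_s\Hom_\nabla(H_s,H'_s)\big/\calU.
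\end{equation}

\begin{lemma}\label{bounded}
Let $\MM$ be a finite product of our stacks, and $(E,\theta)$ the Higgs bundle of a variation on $\MM$. There is a flat bundle $\Phi(E)$ on $\MM$, over $\CC$, with isomorphisms $\Phi(E)_s\cong C^{-1}(E_s,\theta_s)$ for most $s$.
\end{lemma}

\begin{proof}
Take a finite flat cover $Z\to\MM$ as in \S\ref{sub:fam}, and a polarization on $Z$. By (C2), the pull-back $H_s$ of $C^{-1}(E_s,\theta_s)$ to $Z_s$ is the inverse Cartier transform of $E_s|_{Z_s}$. We show that the $H_s$ form a bounded family.

Filter a nilpotent Higgs sheaf $E'$ so that the Higgs field vanishes on the graded pieces. By exactness and (C1), $C^{-1}(E')$ has the same class as $F^*E'$ in $K$-theory. Hence, by (H2), the Chern classes of $H_s$ are numerically trivial, and its Hilbert polynomial does not depend on $s$.

By (H2) and openness of semistability, $E_s|_{Z_s}$ is a semistable Higgs bundle for most $s$. A horizontal subsheaf of $H_s$ is $C^{-1}(E')$ for a Higgs subsheaf $E'$, so it has degree $p\deg E'\leq0$. Thus no proper step $H'$ of the Harder-Narasimhan filtration of $H_s$ is horizontal. The connection gives a non-zero linear map $H'\to(H_s/H')\otimes\Omega^1$. Embedding $\Omega^1_Z$ in a sum of copies of some $\mathcal{O}(m)$, we see that consecutive Harder-Narasimhan slopes differ by at most a constant independent of $s$. So the maximal slope of $H_s$ is bounded. By Langer's theorem in mixed characteristic \cite[Theorem 4.2]{Lan}, torsion-free sheaves with fixed Hilbert polynomial and bounded maximal slope form a bounded family.

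A bundle on $\MM_s$ is a bundle on $Z_s$ with a descent datum on the projective scheme $(Z\times_\MM Z)_s$. Descent data and flat connections on the members of a bounded family are parametrized by schemes of finite type. So there is a scheme $B$ of finite type over $\ZZ$, parametrizing flat bundles on the fibers of a model of $\MM$, such that $C^{-1}(E_s,\theta_s)$ corresponds to a point $b_s\in B(\FF_s)$ for most $s$. The $b_s$ define a point of $B(K)$, and we let $\Phi(E)$ be the corresponding flat bundle.
\end{proof}

By \eqref{homs}, $\Phi$ is an additive functor. By \eqref{homs} and (C2), it commutes with duals, with tensor products, and with pull-back along morphisms defined over $\overline{\QQ}$. These identifications respect compositions and $2$-morphisms, because they do so for most $s$. Over a point, $\Phi$ is extension of scalars along $\sigma$.

\subsection{The formula}
Fix $g\geq2$. Enlarge $A$ so that $\MM_g$, the finitely many $V^a_g$ and $(E^a_g,\theta^a)$, and the decompositions \eqref{pants} of their fibers are defined over it.

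\begin{theorem}\label{formula}
For almost all $s$ and all $a\in(\ZZ/N)^\times$, there is an isomorphism of flat bundles
$$C^{-1}\big((E^a_g,\theta^a)_s\big)\cong (V_g^{ap})_s$$
that respects the decomposition \eqref{pants} at each point $x_P$. In particular, if $ap\equiv1\pmod N$, the $p$-curvature of $(V_g)_s$ is locally conjugate to $\pm F^*\theta^a$.
\end{theorem}

\begin{proof}
Suppose not. Then the statement fails for one value of $a$ on a Zariski dense set $\Sigma$ of closed points, on which $p$ has a fixed class $b$ modulo $N$. Apply the construction of \S\ref{sub:ultra} to $\Sigma$.

Pass from each bundle of $\calV^a$ to its Higgs bundle and then apply $\Phi$. Both operations are functorial for morphisms of variations, and commute with sums, duals, tensor products and the relevant pull-backs. They therefore carry the gluing, forgetful and permutation isomorphisms to isomorphisms satisfying the same axioms. The result is a modular functor $\mathcal{W}$ over $\CC$, with the colors and ranks of $\calV$.

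Each constant is an eigenvalue of an automorphism of a fiber over $\MM_{0,3}$. This automorphism is built from permutation isomorphisms and from isomorphisms between $\overline{\QQ}$-points of the stack. No parallel transport occurs, since the stack has dimension zero. The constants of $\mathcal{W}$ are thus the images under $\sigma$ of those of $\calV^a$, that is, their $b$-th powers. Lemma \ref{recognition} gives $\mathcal{W}\cong\calV^{ab}$.

This isomorphism commutes with gluing and fixes the colors, so it respects \eqref{pants}. Its reduction gives the required isomorphism for most $s\in\Sigma$, a contradiction.
\end{proof}

\section{The $p$-curvature and finiteness of the monodromy}\label{sec:final}

\subsection{The reciprocity law}
We keep the variety $X$ of \S\ref{sub:fam}, and enlarge $A$ so that $X\to\MM_g$ is defined over it. As $A$ is smooth over $\ZZ$, the reductions of this morphism lift to $W_2$. By (C2), Theorem \ref{formula} can be pulled back to $X$.

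\mainA

\begin{proof}
Let $ap\equiv1\pmod N$. By Theorem \ref{formula}, the $p$-curvature $\psi$ of $V_g$ on $X_s$ is nilpotent, and it vanishes exactly when $\theta^a$ vanishes on $X_s$. The $p$-curvature of $\End(V_g)$ is $\operatorname{ad}\psi$, which by nilpotence vanishes exactly when $\psi$ does. For almost all $s$, each of the finitely many $\theta^a$ vanishes on $X_s$ if and only if it vanishes on $X$. So (i) and (iii) are equivalent by Proposition \ref{families}.

Clearly (ii) implies (i). Assume (iii). By Proposition \ref{closed}, each $V_g^{p^i}$ is its own associated graded, with zero Higgs field. Theorem \ref{formula} gives $(V_g^{p^{i+1}})_s\cong F^*(V_g^{p^i})_s$, with the canonical connection on the right. If $n$ is the order of $p$ modulo $N$, we get a horizontal isomorphism $(V_g)_s\cong (F^n)^*(V_g)_s$. Taking endomorphisms, it descends to $\mathcal{M}_g$ and pulls back to $S_s$. By the Lang torsor construction \cite{LS}, on a finite \'etale cover there is a basis of sections $v$ that this isomorphism sends to $(F^n)^*v$. Such sections are horizontal, which proves (ii).
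\end{proof}

\mainB

\begin{proof}
Since the connection has regular singularities, (ii) implies (i). We have already noted that (ii) holds for $k=1$, so let $k\geq2$. Every dense open subset of $\Spec A$ has closed points of every large characteristic. By Theorem \ref{thmA} and Dirichlet's theorem, (i) implies that $(\ZZ/\kappa)^\times=\{\pm1\}$. Thus $\kappa\in\{4,6\}$, which is (iii). Finally, if $\kappa\in\{4,6\}$, then every conjugate of $V_g$ is unitary by Proposition \ref{closed}, and (ii) follows from Corollary \ref{criterion}.
\end{proof}

\subsection{Subquotients}
Theorem \ref{formula} matches the constituents of $V_g$ modulo $p$ with constituents of a conjugate. It does not say that this matching is the one given by Galois conjugation. We avoid the issue by using only that both matchings respect \eqref{pants}.

\mainC

\begin{proof}
Let $T$ be the given sum of tensor powers of $\End(V_g)$, on $X$, and let $T^a$ be the same construction on $V_g^a$. They are semisimple by (H1). Since $\pi_1(X^\circ)\to\pi_1(X)$ is surjective, flat subbundles of $T|_{X^\circ}$ extend to $X$. We may therefore assume that $W$ is an irreducible flat subbundle of $T$. By Corollary \ref{criterion} it suffices to show that $\tau W$ is unitary for each automorphism $\tau$ of $\CC$. Fix $\tau$, and let $a\in(\ZZ/N)^\times$ be its class.

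\emph{Step 1: a grading of one fiber.} By hypothesis there is a point $x\in X$ whose image is isomorphic to some $x_P$. Then \eqref{pants} decomposes the fibers $T_x$ and $T^a_x$ into summands indexed by the same tuples of colorings. If $r=2$ or $k=2$, all spaces $V_0(\lambda,\mu,\nu)$ have dimension at most one (for $k=2$ by level-rank duality). So the non-zero summands are lines, and each of them has a Hodge degree in $T^a_x$. Let $T_x[j]\subset T_x$ be the sum of the lines whose counterparts in $T^a_x$ have degree $j$.

\emph{Step 2: there are a degree $j$ and a non-zero horizontal map $f:W\to T$ with $f(W_x)\subset T_x[j]$.} Suppose not. Then the finitely many linear maps
\begin{equation}\label{evaluation}
\Hom_\nabla(W,T)\longrightarrow\Hom\big(W_x,\,T_x/T_x[j]\big)
\end{equation}
are injective. As $X$ is proper, generic base change shows that the corresponding maps for $W_s$ and $T_s$ are injective for almost all $s$. By Dirichlet's theorem we can choose such an $s$ with $p$ large and $ap\equiv1\pmod N$, at which Theorem \ref{formula} holds and $W_s$ has zero $p$-curvature.

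Let $(E,\theta)$ be the reduction at $s$ of the Higgs bundle of $T^a$. Theorem \ref{formula} and (C2) give an isomorphism $C^{-1}(E,\theta)\cong T_s$. At $x$ it takes the Frobenius twist of $E^j_x$ to $T_x[j]_s$, because these are sums of corresponding lines. The subbundle $W_s$ is $C^{-1}(E')$ for a Higgs subbundle $E'\subset E$, and $\theta$ vanishes on $E'$ by (C1).

Let $\pi_j:E\to E$ be the projection onto $E^j$. Since $\theta\pi_j=\pi_{j-1}\theta$, the restriction $\pi_j:E'\to E$ is a morphism of Higgs bundles. It is non-zero for some $j$. Its inverse Cartier transform is a non-zero horizontal map $W_s\to T_s$ that sends the fiber at $x$ into $T_x[j]_s$. This contradicts the injectivity of \eqref{evaluation} at $s$.

\emph{Step 3: unitarity.} As $W$ is irreducible, $f$ is injective. Apply $\tau$, and use the isomorphism $\tau\calV\cong\calV^a$, which respects \eqref{pants}. We obtain an embedding of local systems $\tau W\subset T^a$ whose fiber at $x$ lies in Hodge degree $j$.

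In the decomposition (H1) of $T^a$, this subsystem is $L_i\otimes h$ for some $i$ and some non-zero $h\in H_i$. Let $v$ be a degree in which $h$ has a non-zero component. Every degree $u$ of $L_i$ then satisfies $u+v=j$. So $L_i$ has a single degree, and $\tau W\cong L_i$ is unitary.
\end{proof}

\subsection{Abelianization}
We finish by showing that one conjugate has too many Hodge degrees to come from spectral curves. For odd $\kappa$ all Hodge numbers of the $\SL_2$ theory are computed in \cite{Go24}; see also \cite{BFM}. We derive the small part that we need from Lemma \ref{ranktwo}. The \emph{length} of a variation is the difference between its largest and smallest degrees.

\mainD

\begin{proof}
Choose $a\equiv2\pmod\kappa$ and put $m=(k-1)/2$. Label the colors by $0,\dots,k$, and let $e_n$ be the degree of the line $V^a_0(n,1,n+1)$, so that $e_0=0$. For $1\leq n\leq k-1$, the degrees of $V^a_0(n,1,1,n)$ are $2e_{n-1}$ and $2e_n$. By Lemma \ref{ranktwo}(i) this local system is unitary exactly when
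$$\sin\frac{2\pi n}{\kappa}\,\sin\frac{2\pi(n+2)}{\kappa}>0.$$
This holds for $n<m$ and fails for $n=m$. Hence $e_n=0$ for $n<m$, and $e_m=\pm\frac12$.

The path of length $m$ that starts at $m$ and alternates between $m$ and $m+1$ has degree $me_m$. Let $m'$ be its endpoint. Then $me_m$ is a degree of $V_0^a(m,\omega^m,m')$, which has the boundary restriction
$$\bigoplus_n V_0^a(m,n,m')\otimes V_0^a(n,\omega^m).$$
The second factors have degree zero, since paths of length $m$ from $0$ involve only $e_0,\dots,e_{m-1}$. So some line $V_0^a(m,n,m')$ has degree $me_m$.

Take a cycle of length $2g-2$ and double every second edge. This trivalent graph of genus $g$ can be colored so that $m,n,m'$ meet at each vertex. In \eqref{pants} this coloring has degree $\pm(g-1)m$, and the zero coloring has degree zero. So $V_g^a$ has length at least $(g-1)m$.

Replacing $S$ by $X^\circ$, we may assume that $S$ maps to $\MM_g$. The image of $\pi_1(S)$ has finite index, and corresponds to a finite \'etale cover $\pi:\MM'\to\MM_g$. By (H1), an irreducible constituent $L$ of $V_g^a|_S$ can be realized as a subvariation. As $S$ dominates $\MM'$, it comes from a subvariation of $\pi^*V^a_g$. Since $\kappa$ is prime, $V_g^a$ is irreducible by Roberts' theorem \cite{Rob}. The trace map $\pi_*L\to V_g^a$ is therefore a surjection of variations, and $L$ also has length at least $(g-1)m$.

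On the other hand, let $\tau$ have class $a$. The local system $\tau\mathcal{L}$ is trivial on a finite \'etale cover $Y'$ of $Y$. Over a dense open subset of $S$, the cohomology of the fibers of $Y'\to S$ is a graded-polarizable variation of mixed Hodge structures with degrees in $[0,d]$. By (H1), every irreducible subquotient $L'$ of $R^if_*\tau\mathcal{L}$ is a variation of length at most $d$.

By hypothesis $L'\cong L\otimes\chi$ for some such $L$ and $L'$, and some $\chi$ of rank one. Taking determinants shows that $\chi$ is unitary. The uniqueness in (H1) then shows that $L$ and $L'$ have the same length. Hence $d\geq(g-1)m$.
\end{proof}

\end{document}
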